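# Long-time tail of the 2-dimensional anisotropic KPZ equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the stationary anisotropic Kardar–Parisi–Zhang equation in two dimensions at a fixed coupling $\lambda>0$. Its bulk diffusivity has been shown to grow like $\sqrt{\log t}$, up to powers of $\log\log t$ and in the sense of Laplace transforms. We determine the Green–Kubo integrand itself. The autocorrelation of the total non-linearity is asymptotic to $1/(4\sqrt\pi\,\lambda\,t\sqrt{\log t})$, pointwise in time, and this relation can be differentiated any number of times. We also identify the tail conditionally on the initial interface. Two integrations give $D_{bulk}(t)=\lambda\sqrt{\log t/\pi}+O((\log t)^\varepsilon)$.

---

For many systems out of equilibrium, two is the critical dimension: the non-linearity is marginal, and its trace is a slow decay of current correlations. In fluids, mode-coupling and Renormalization Group arguments predict a long-time tail $1/(t\sqrt{\log t})$ [1,2]. The rigorous works on critical models that we know of concern time integrals of such correlations. Here we prove the tail itself for a model of stochastic growth.

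The anisotropic KPZ (AKPZ) equation, introduced for vicinal surfaces by Wolf [3], is

$$\partial_tH=\tfrac12\Delta H+\lambda\,\mathcal N(H)+\xi,\qquad \mathcal N(H)=\Pi\big((\Pi\partial_1H)^2-(\Pi\partial_2H)^2\big).\tag{1}$$

Here $\xi$ is space-time white noise and $\Pi$ removes the Fourier modes $|k|>1$. As in [4,5], we work on the torus of side $2\pi N$ and start from the Gaussian free field, which is stationary [6]. Set

$$\mathcal J(t)=\int\mathcal N(H(t))\,dx,\qquad C_N(t)=\frac{\mathbb E[\mathcal J(t)\mathcal J(0)]}{(2\pi N)^2}.$$

We show below that $C_N$ has a limit $C$ as $N\to\infty$. The bulk diffusivity is given by the Green–Kubo formula [5]

$$D_{bulk}(t)=1+\frac{2\lambda^2}{t}\int_0^t\!\!\int_0^sC(r)\,dr\,ds .$$

Cannizzaro, Erhard and Toninelli [4] showed that $(\log t)^\delta\le D_{bulk}(t)\le(\log t)^{1-\delta}$ in the Laplace sense, and conjectured $\delta=1/2$. In [5] they obtained this exponent, still in the Laplace sense, up to factors $(\log\log t)^{\pm(5+\varepsilon)}$. They found the exact diffusivity when $\lambda$ is sent to zero with the scale [7]. At fixed coupling, sharp diffusivities and Gaussian limits are known for Burgers equations [8,9], for asymmetric exclusion [10], and for diffusion in a critical random drift [11].

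Asymptotics of $D_{bulk}$, however precise, cannot simply be differentiated. The process is not reversible, so $C$ has no reason to be positive or monotone. Our main result is the following.

**Theorem 1.** *Let $\lambda>0$. As $N\to\infty$, $C_N$ converges locally uniformly, with all its derivatives, to a function $C$. For every integer $m\ge0$ and every $\varepsilon>0$, as $t\to\infty$,*

$$C^{(m)}(t)=\frac{(-1)^m\,m!}{4\sqrt\pi\,\lambda\;t^{m+1}\sqrt{\log t}}\Big(1+O\big((\log t)^{-1/2+\varepsilon}\big)\Big).\tag{2}$$

*Moreover, with $D(t)=\lambda\sqrt{\log t/\pi}$, one has $D_{bulk}(t)=D(t)+O((\log t)^\varepsilon)$.*

In particular, $C$ is eventually positive, decreasing and convex. The second result says where the tail comes from. Given the initial interface, the expected non-linearity is that of the interface smoothed by a heat flow of diffusivity $D(t)$.

**Theorem 2.** *Let $\tilde{\mathcal J}(t)=\int\mathcal N\big(e^{tD(t)\Delta/2}H(0)\big)dx$. For every $\varepsilon>0$ and large $t$,*

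$$\limsup_{N\to\infty}\frac{\mathbb E\big[\big(\mathbb E[\mathcal J(t)\,|\,H(0)]-\tilde{\mathcal J}(t)\big)^2\big]}{(2\pi N)^2}\lesssim\frac1{t\,(\log t)^{1-\varepsilon}} .$$

The variance per unit area of $\tilde{\mathcal J}(t)$ is asymptotic to $1/(8\pi tD(t))$, so the error is of lower order.

A mode-coupling heuristic, which the proof does not use, explains the constants. For a linear equation with diffusivity $D$ one computes $C(t)\sim1/(4\pi Dt)$. The Green–Kubo formula suggests $D'=2\lambda^2C$. Together these give $D^2\sim\lambda^2\log t/\pi$, in agreement with the weak coupling formula of [7].

The proof constructs the resolvent, at complex frequencies of size about $1/t$, up to an arbitrary negative power of $\log t$. Its main ingredient is a corrector for the short-wavelength part of $\mathcal J$ that has compact support in physical space. This corrector contains the non-perturbative small scales. Once it is attached to the slow modes, what remains is weakly coupled.

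Several tools come from earlier work. The variational bounds go back to [12], and the idea of a fluctuation–dissipation equation to [13]. Estimates on the particle number appear in [13,14], and the separation of hard splittings in [8,15]. Conjugation by a weight is the method of Agmon and Combes–Thomas, which we combine with interpolation in the manner of Šneĭberg [16].

***The generator.*** At a fixed time, $(-\Delta)^{1/2}H$ is a white noise, so observables can be expanded in its Fock space. An $n$-particle kernel of total momentum $k$ is a function on $\{k_1+\dots+k_n=k\}$, with

$$\|f\|^2=n!\int|f|^2\,dk_2\cdots dk_n .$$

Each momentum integral includes a factor $(2\pi)^{-2}$. Unless stated otherwise, kernels are symmetric and have total momentum zero; then $\|f\|^2$ is the variance per unit area.

For two particles with momenta $p,q=k/2\pm r$, put

$$\mathfrak n_k(r)=\frac{p_2q_2-p_1q_1}{|p||q|}\,\mathbf 1_{|p|,|q|,|k|\le1}.$$

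The kernel of $\mathcal J$ is $\mathfrak n=\mathfrak n_0=\cos2\theta\,\mathbf 1_{|r|\le1}$, where $\theta$ is the angle of $r$. By [5,6], the generator is $\mathcal L=-S+A$ with $A=A_++A_-$ and $A_-=-A_+^*$. The operator $S$ multiplies by $\frac12\sum|k_i|^2$. For $f$ with $n$ particles and $g$ with $n+1$,

$$A_+f=n\lambda\,\mathrm{Sym}\big[|k_1|\,\mathfrak n_{k_1}(r)f(k_{1:n})\big],$$

$$A_-g=-n(n+1)\lambda\,\mathrm{Sym}\Big[|k_1|\int\mathfrak n_{k_1}(r)\,g(\tfrac{k_1}2+r,\tfrac{k_1}2-r,k_{2:n})\,dr\Big].$$

In the first formula, particle $1$ is replaced by the pair $k_1/2\pm r$. On the torus the integrals are Riemann sums, and $C_N(t)=\langle\mathfrak n,e^{t\mathcal L}\mathfrak n\rangle$.

Fix a large time $T$ and write

$$\mu=1/T,\qquad L=\log T,\qquad E=\mu+S,\qquad\|f\|_{\pm1}=\|E^{\pm1/2}f\|.$$

When the mass $\mu$ is replaced by $\nu$, we write $\|\cdot\|_{\pm1,\nu}$. A quantity is *negligible* if it is $O(L^{-p})$ for every $p$.

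**Lemma 1.** *Restrict $A_+$ to $|r|\le\varrho$, where $\varrho$ may depend on the value of $E$ before the splitting. On $n$ particles, the restricted operator and its adjoint have norm at most*

$$c\,\big(n\log(2+n\sup\varrho^2/E)\big)^{1/2}$$

*from $\|\cdot\|_1$ to $\|\cdot\|_{-1}$. This holds for any mass and any total momentum.*

*Proof.* Write the restricted form $\langle g,A_+f\rangle$ as $(n+1)!\,n\lambda\int\bar g\,|k_1|\mathfrak n_{k_1}f$. Apply Cauchy–Schwarz with the weight $h=|r|^2+E/n$.

The integral $\int_{|r|\le\varrho}dr/h$ gives the logarithm. By symmetry, $\int|k_1|^2|f|^2\le\frac2n\int E|f|^2$. If $E'$ is the value of $E$ after the splitting, then $h\le\frac12(|p|^2+|q|^2)+2E'/n$. By symmetry again, $\int h|g|^2\le\frac4n\int E'|g|^2$. ∎

The same proof works on the torus when $N$ is large in terms of $n$ and the mass.

In the plane, the hard splittings can be computed exactly. Fix $\Lambda\ge8$ and let $V$ be $A_+$ restricted to $|r|^2\ge\Lambda E$. The two new particles then have strictly larger momenta than all the others. Different terms of the symmetrization therefore have disjoint supports. For any function $h$, it follows that $V^*h(E)V$ is multiplication by

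$$\sigma_h=2\lambda^2\sum_i|k_i|^2\int_{|r|^2\ge\Lambda E}\mathfrak n_{k_i}(r)^2\,h\big(E-\tfrac14|k_i|^2+|r|^2\big)\,dr.\tag{3}$$

The argument of $h$ lies between $|r|^2$ and $(1+1/\Lambda)|r|^2$. Taking $h=1/E$ gives $\|Vf\|_{-1}^2\lesssim L\|f\|_1^2$. Lemma 1 applies to $A_+-V$. So, on at most $M$ particles,

$$\|A_\pm f\|_{-1}\le\tfrac12B_M\|f\|_1,\qquad 1\le B_M\lesssim(L+M\log M)^{1/2}.\tag{4}$$

It will matter that the two terms in (4) add instead of multiplying. On the torus we only use Lemma 1, which gives $B_M\lesssim(M\log(M/\mu))^{1/2}$.

***Truncation of the particle number.*** Let $\mathcal L_M$ be the compression of $\mathcal L$ to at most $M$ particles. Let $\omega$ multiply the $n$-particle component $f_n$ by $\omega_n=e^{n/(5B_M)}$. Then

$$\mathrm{Re}\langle\omega^2f,Af\rangle=\sum_n(\omega_{n+1}^2-\omega_n^2)\,\mathrm{Re}\langle f_{n+1},A_+f_n\rangle\le\tfrac12\|\omega f\|_1^2.\tag{5}$$

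Hence $\|\omega e^{t\mathcal L_M}\mathfrak n\|\lesssim e^{\mu t/2}$. On $M$ particles, $A_+$ has $L^2$ norm $O(M^{3/2})$. On a large torus, Duhamel's formula therefore gives

$$\|e^{t\mathcal L}\mathfrak n-e^{t\mathcal L_M}\mathfrak n\|\lesssim t\,e^{\mu t/2}M^{3/2}\exp\Big(-c\sqrt{M/\log(M/\mu)}\Big).\tag{6}$$

On kernels supported in $\{|k_i|\le1\}$, the operator $\mathcal L_M$ is bounded uniformly in $N$. Expanding the exponential produces Riemann sums of bounded, almost everywhere continuous functions. Thus $\langle\mathfrak n,e^{t\mathcal L_M}\mathfrak n\rangle$ converges to its planar version as $N\to\infty$.

By (6), $C_N$ converges as well. So do its derivatives, because $C_N^{(m)}(t)=\langle(\mathcal L^*)^m\mathfrak n,e^{t\mathcal L}\mathfrak n\rangle$ and $(\mathcal L^*)^m\mathfrak n$ has norm bounded uniformly in $N$.

From now on we work in the plane, with $M=\lfloor L^4\rfloor$. The error (6) at time $T$, and its Laplace transform at $\mu$, are then smaller than any power of $1/T$. Set

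$$R(z)=(z-\mathcal L_M)^{-1},\qquad\Phi(z)=\langle\mathfrak n,R(z)\mathfrak n\rangle.$$

By (4) we may take $B=L^3$ in place of $B_M$. Let $z=\mu-x+iy$ with $x\le|y|/(4B)$. If $x\|f\|^2\le\frac12\|f\|_1^2$, the real part of $\langle f,(z-\mathcal L_M)f\rangle$ is at least $\frac12\|f\|_1^2$. Otherwise its imaginary part has modulus at least $B\|f\|_1^2$. Therefore

$$\|R(z)g\|_1\le2\|g\|_{-1}\quad\text{on and to the right of }\gamma=\{\mu-|y|/(4B)+iy:\ y\in\mathbb R\}.\tag{7}$$

Transposing $\mathcal L_M$ changes the sign of $A$, and so does conjugating it by $(-1)^n$. It follows that $\langle g,R(z)h\rangle=\langle h,R(z)g\rangle$ for real two-particle kernels. At $z=\mu$ this form is non-negative, so it obeys the Cauchy–Schwarz inequality.

***A first bound on the diffusivity.*** Fix $0<\varepsilon<1/20$ and put $a=\frac12-\varepsilon$. Let $\mathfrak n^{<\kappa}$ and $\mathfrak n^{>\kappa}$ be the restrictions of $\mathfrak n$ to $|r|\le\kappa$ and $|r|>\kappa$.

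**Lemma 2.** *One has $\Phi(\mu)\gtrsim L^a$. If $\mu\le\kappa^2\le\sqrt\mu$, then*

$$\langle\mathfrak n^{<\kappa},R(\mu)\mathfrak n^{<\kappa}\rangle\lesssim1+L^{-a}\log(\kappa^2/\mu).$$

*Proof.* Put $y=1+\log_+(1/E)$, $\mathsf p=1/(Ey^a)$ and $\mathsf q=Ey^{1-a}$. Since $a<1/2$, we can choose $\delta>0$ with

$$\vartheta=\frac{a(1+\delta)}{(1-a)(1-\delta)}<1 .$$

In (3) we have $\mathfrak n_{k_i}^2=\cos^22\theta+O(\Lambda^{-1/2})$ wherever the cut-off is inactive. Take $\Lambda$ large and then $y_1$ large, and let $c_0=\lambda^2/(2\pi)$. Radial integration gives

$$\sigma_{\mathsf p}\le\frac{(1+\delta)c_0}{1-a}\,\mathsf q\ \text{ everywhere},\qquad\sigma_{1/\mathsf q}\ge\frac{(1-\delta)c_0}{a\,\mathsf p}\ \text{ on }\Omega=\{S\ge\Lambda\mu,\ y\ge y_1\}.$$

Given a real kernel $g_0$ with two or three particles, define

$$v_j=\mathsf q^{-1}V\sigma_{1/\mathsf q}^{-1}\mathbf 1_\Omega g_j,\qquad g_{j+1}=Vv_j,\qquad v=\sum_{j\le L}v_j .$$

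By (3), $V^*v_j=\mathbf 1_\Omega g_j$ and

$$\langle v_j,\mathsf qv_j\rangle+\langle g_j,\mathsf pg_j\rangle\lesssim\vartheta^j\langle g_0,\mathsf pg_0\rangle .$$

The sum defining $v$ telescopes:

$$g_0+(V-V^*)v=\sum_{j\le L}\mathbf 1_{\Omega^c}g_j+g_{\lfloor L\rfloor+1}.$$

For $j\ge1$, $g_j$ is supported in $\{S\ge\Lambda\mu\}$, so $E^{-1}\lesssim\mathsf p$ on the support of $\mathbf 1_{\Omega^c}g_j$. For the last term use $E^{-1}\le(1+L)^a\mathsf p$. The operator $A-(V-V^*)$ is bounded by Lemma 1, and its growth in the particle number is absorbed by $\vartheta^j$. Altogether,

$$\|v\|_1^2+\|g_0+Av\|_{-1}^2\lesssim\langle g_0,\mathsf pg_0\rangle+\|\mathbf 1_{S<\Lambda\mu}\,g_0\|_{-1}^2.\tag{8}$$

If $g$ is real and $u=R(\mu)g$, then $\langle g,u\rangle=\|u\|_1^2$. For every real $f$ with fewer than $M$ particles,

$$\langle f,g\rangle=\langle f,Eu\rangle+\langle Af,u\rangle.\tag{9}$$

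For the upper bound take $g=g_0=\mathfrak n^{<\kappa}$ and $f=v$. Since $v\perp g$, (9) gives $\|u\|_1\le\|v\|_1+\|g+Av\|_{-1}$. Now apply (8), noting that $y\gtrsim L$ on the support of $g$.

For the lower bound take $g=\mathfrak n$, $f_2=\mathfrak n/\mathsf q$, $g_0=Vf_2$ and $f=f_2+v$. Then $\langle f,\mathfrak n\rangle=\langle f_2,\mathsf qf_2\rangle\asymp L^a$. By (8) and Lemma 1, $\|f\|_1^2+\|Af\|_{-1}^2\lesssim L^a$. So (9) gives $\|u\|_1^2\gtrsim L^a$. ∎

***Weights in physical space.*** After Fourier transform, a kernel of total momentum zero is a translation-invariant function of $x_1,\dots,x_n$, and $S=-\frac12\Delta$. Norms are taken modulo translations, for instance by fixing the last point. Define

$$w=1+\max_{i,j}|x_i-x_j|,\qquad\text{so that }|\nabla w|\le\sqrt2 .$$

This weight does not change when a point is duplicated.

Let $\Theta$ be $(-1)^n$ times the rotation by $\pi/2$. It commutes with $\mathcal L$ and with $w$, and $\Theta\mathfrak n=-\mathfrak n$. We have two Hardy inequalities:

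$$\|f/w\|\le\sqrt3\,\|\nabla f\|\quad\text{if $n\ge3$, or if $n=2$ and $\Theta f=-f$};\tag{10}$$

$$\|f/w\|\lesssim L\|f\|_1\quad\text{for all $f$ with $n\ge2$}.\tag{11}$$

For $n\ge3$, (10) is the classical inequality in dimension $2n-2$, because $\sum|x_i-\bar x|^2\le nw^2$, where $\bar x$ is the centre of mass. For $n=2$, it is Poincaré's inequality on circles, since $f$ has zero angular mean.

For (11) it remains to treat radial functions in the plane. For $|x|\le\mu^{-1/2}$ these satisfy $|f(x)|^2\lesssim\log(2+1/(\sqrt\mu|x|))\|f\|_1^2$, which we integrate against $w^{-2}$. For larger $|x|$, use $w^{-2}\le\mu$.

Let $m_j$ be the Fourier multiplier $(k_j/|k|)\mathbf 1_{|k|\le1}$, and let $\tau$ denote restriction to $x_1=x_2$. For symmetric kernels with $n+1$ and $n\ge2$ particles, $\langle g,A_+f\rangle$ equals

$$\mathfrak a(g,f)=(n+1)!\,n\lambda\sum_{j,l=1}^2(-1)^j\int\overline{\tau\,m_j^{(1)}m_j^{(2)}g}\;\;m_l^{(1)}\big(-i\partial_l^{(1)}f\big).$$

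Superscripts indicate the particle acted on. We use this formula for non-symmetric functions too.

**Lemma 3.** *For real $|s|\le1/4$ and translation-invariant $f,g$,*

$$|\mathfrak a(g,f)|\lesssim(nL)^{3/2}\|w^{-s}g\|_1\|w^sf\|_1 .$$

*Proof.* The Riesz transforms and the disc multiplier are bounded on $L^2(\mathbb R^2,|x|^{2s})$ for $|s|<1/2$ [17]. As a function of one point $x_i$, the weight $w$ is comparable to $b+|x_i-x_{\rm last}|$, where $b\ge1$ depends only on the other points. For $s\ge0$, $(b+|x|)^{2s}\asymp b^{2s}+|x|^{2s}$. Using duality for $s<0$, we see that $m_j^{(i)}$ is bounded on $L^2(w^{2s})$. With (11),

$$\|w^sm_l^{(1)}\partial_l^{(1)}f\|\lesssim L\|w^sf\|_1 .$$

Now fix an even, smooth probability density $\phi$ supported in the unit disc. Then $\hat\phi>0$ on the unit disc. So $m_j^{(1)}m_j^{(2)}g=\phi*_1h$, where $h$ is obtained from $g$ by multipliers that are bounded on $L^2(w^{-2s})$ and commute with $\nabla$. Because $\phi$ has range one,

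$$|w^{-s}\tau(\phi*_1h)|\lesssim\tau\big(\phi*_1(w^{-s}|h|)\big).$$

Cauchy–Schwarz in Fourier space gives $\|\tau(\phi*_1u)\|^2\lesssim L\|u\|_1^2$ for every $u$.

For three or more points, (10) and the inequality $\sqrt6\,|s|<1$ show that $\|w^{-s}h\|_1$ is comparable to $\sqrt\mu\|w^{-s}h\|+\|w^{-s}\nabla h\|$. The same is true for $g$. Hence $\|w^{-s}|h|\|_1\lesssim\|w^{-s}g\|_1$, and the lemma follows. ∎

***A corrector with compact support.*** Define

$$W=\sqrt L\,(\log L)^4,\qquad\kappa_j=\sqrt\mu\,e^{2(j+1)W},\qquad\ell_j=e^W/\kappa_j .$$

The index $j$ runs from $0$ to $J+2$, where $J$ is fixed independently of $T$. Constants, including the exponent $c$ in $L^c$, may depend on $J$. Any positive power of $e^{-W}$ or of $\kappa_j$ is negligible.

**Lemma 4.** *For each $j$ there is $\chi^j$, with at most $L$ particles and supported in $\{w\le\ell_j\}$, such that*

$$\|\chi^j\|_1\lesssim\sqrt L,\qquad\|\chi^j\|\lesssim\ell_j\sqrt L,$$

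*and $\|(\mu-\mathcal L)\chi^j-\mathfrak n^{>\kappa_j}\|_{-1}$ is negligible.*

*Proof.* Drop the index $j$. Work in the sector $\Theta=-1$ with at most $M_0=\lfloor L\rfloor$ particles. There (10) holds, and (4) holds with $B_0\asymp\sqrt{L\log L}$.

Let $u=(\mu-\mathcal L_{M_0})^{-1}\mathfrak n^{>\kappa}$. By (5), $\|\omega u\|_1\lesssim\sqrt L$. Since $\omega_{M_0}\ge\exp(c\sqrt{L/\log L})$, the top component $u_{M_0}$ is negligible in $\|\cdot\|_1$.

We claim that

$$\|w^\eta u\|_1\lesssim\sqrt L\,\kappa^{-\eta},\qquad\eta=L^{-1/2}(\log L)^{-2}.\tag{12}$$

For $f,g$ with compact support modulo translations and $\|f\|_1=\|g\|_1=1$, the function

$$b(s)=\langle w^{\bar s}g,Aw^{-s}f\rangle$$

is entire. By (10), multiplication by $w^{iy}$ has norm $O(1+|y|)$ for $\|\cdot\|_1$. Thus (4) gives $|b(s)|\lesssim B_0(1+|s|)^2$ on $\mathrm{Re}\,s=0$. Lemma 3 gives $|b(s)|\lesssim L^3(1+|s|)^2$ on $\mathrm{Re}\,s=\pm1/4$.

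The three-lines theorem, applied to $b(s)/(2+s)^2$, yields $|b(s)|\lesssim B_0$ for $|s|\le1/\log L$. By Cauchy's estimate,

$$|b(\eta)-b(0)|\lesssim B_0\,\eta\log L\longrightarrow0 .$$

Also, by (10),

$$\mathrm{Re}\langle w^\eta f,Ew^{-\eta}f\rangle=\|f\|_1^2-\tfrac{\eta^2}2\|f\nabla w/w\|^2=(1-O(\eta^2))\|f\|_1^2 .$$

Since $A$ is antisymmetric, the form of $w^\eta(\mu-\mathcal L_{M_0})w^{-\eta}$ is therefore bounded and coercive, with coercivity constant $1/2$.

For the source, write $\mathfrak n^{>\kappa}=r\cdot h$ with $h=r\,\mathfrak n^{>\kappa}/|r|^2$. Integration by parts and (10) give

$$|\langle w^\eta g,\mathfrak n^{>\kappa}\rangle|\lesssim\|g\|_1\|w^\eta h\| .$$

We have $\|h\|\lesssim\sqrt L$. The function $\mathbf 1_{|r|>1}\,r\cos2\theta/|r|^2$ has finite $\dot H^{1/4}$ norm, so scaling gives $\|w^{1/4}h\|\lesssim\sqrt L\,\kappa^{-1/4}$. By Hölder's inequality, $\|w^\eta h\|\lesssim\sqrt L\,\kappa^{-\eta}$.

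The Lax–Milgram theorem now provides a solution $f$ of the conjugated equation with $\|f\|_1\lesssim\sqrt L\,\kappa^{-\eta}$. The function $w^{-\eta}f$ solves the original equation, so it equals $u$. This proves (12).

Finally set $\chi=\zeta(w/\ell)u$, where $\zeta$ is smooth, equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. By (10) and (12),

$$\|u-\chi\|_1\lesssim\sqrt L\,(\kappa\ell)^{-\eta}=\sqrt L\,e^{-(\log L)^2}.$$

The residual $(\mu-\mathcal L)\chi-\mathfrak n^{>\kappa}$ equals $-(\mu-\mathcal L)(u-\chi)-A_+u_{M_0}$, which is negligible by (4). The bound on $\|\chi\|$ follows from (10) and the support condition. ∎

Let $\gamma_0$ be the part of $\gamma$ where $|z|\le L^6\mu$. Since $\sqrt\mu\,\ell_j\le e^{-W}$, Lemma 4 and (7) imply that

$$\|R(z)\mathfrak n^{>\kappa_j}-\chi^j\|_1\ \text{ is negligible, uniformly for }z\in\gamma_0.\tag{13}$$

Define the effective diffusivities

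$$D_j=1+2\lambda^2\langle\mathfrak n,R(\mu)\mathfrak n^{>\kappa_j}\rangle .$$

By symmetry of the resolvent,

$$\langle\mathfrak n,R(\mu)\mathfrak n^{<\kappa_j}\rangle=\langle\mathfrak n^{<\kappa_{j+1}},R(\mu)\mathfrak n^{<\kappa_j}\rangle+\langle R(\mu)\mathfrak n^{>\kappa_{j+1}},\mathfrak n^{<\kappa_j}\rangle .$$

The first term is $O(WL^{-a})$, by Lemma 2 and Cauchy–Schwarz. The second is negligible, by (13) and the bound $\|\chi^{j+1}\|\,\|\mathfrak n^{<\kappa_j}\|\lesssim\sqrt L\,e^{-W}$. So, for $j\le J+1$ and a suitable $c>0$,

$$D_j=1+2\lambda^2\Phi(\mu)+O(WL^{-a}),\qquad D_j\ge D_*:=cL^a.\tag{14}$$

***Dressing the slow modes.*** Fix $1\le j\le J+1$. Write $\chi=\chi^j$, $\kappa=\kappa_j$, $\ell=\ell_j$ and $\rho=2\kappa_{j-1}$, so that $\rho\ell=2e^{-W}$. We first move $\chi$ to total momentum $k$ by setting $\chi_k=e^{ik\cdot\bar x}\chi$. Let $\delta_k$ denote the unit one-particle kernel of momentum $k$.

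**Lemma 5.** *Uniformly in $|k|\le\rho$,*

$$(S-A)\chi_k=\mathfrak n_k\mathbf 1_{|r|>\kappa}+\lambda|k|\beta_k\,\delta_k+e_k,$$

*where $\|e_k\|_{-1}$ and $1+2\lambda^2\beta_k-D_j$ are negligible.*

*Proof.* The one-particle component is as stated, with $\beta_k=\langle\mathfrak n_k,\chi_k\rangle$. In the relative momentum $r$, the two-particle parts of $\chi_k$ and $\chi$ coincide, and

$$|\mathfrak n_k-\mathfrak n|\lesssim\min(1,|k|/|r|)\,\mathbf 1_{|r|\le1}+\mathbf 1_{||r|-1|\le|k|}.$$

The first term has $L^2$ norm $O(\rho\sqrt L)$. The second has $\|\cdot\|_{-1}$ norm $O(\sqrt\rho)$. Hence $\beta_k-\langle\mathfrak n,\chi\rangle$ is negligible, and so is $\|(\mathfrak n_k-\mathfrak n)\mathbf 1_{|r|>\kappa}\|_{-1}$. With (13), this proves the claim about $\beta_k$.

For the other components, put $Z=e^{ik\cdot\bar x}$ and $\nu=\mu+|k|^2$. On $n$ particles, $Z^{-1}SZ=S+|k|^2/(2n)$. Hence $\|g\|_{1,\nu}\lesssim\sqrt n\,\|Zg\|_1$, and it suffices to bound the errors against $\|g\|_{1,\nu}$. The terms $\mu\chi$ and $|k|^2\chi/(2n)$ cost at most $\rho\|\chi\|$, which is negligible.

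To compare $Z^{-1}AZ$ with $A$, factor $Z=e^{ik\cdot x_{\rm last}}Y$. The last particle is a spectator in $\mathfrak a$, so $\mathfrak a(Zg,Zf)=\mathfrak a(Yg,Yf)$. The function $Y$ is translation invariant, with $|Y-1|\le\min(2,|k|w)$ and $|\nabla Y|\le|k|$.

By (11), a function $\Xi$ with $|\Xi|\le\alpha$ and $|\nabla\Xi|\le\alpha(\sqrt\nu+1/w)$ is a multiplier of norm $O(\alpha L)$ for $\|\cdot\|_{1,\nu}$. Therefore

$$\|w^{-1/4}(Y-1)g\|_1\lesssim L\rho^{1/4}\|g\|_{1,\nu},$$

$$\|w^{1/4}Y\chi\|_1\lesssim L^c\ell^{1/4},\qquad\|(Y-1)\chi\|_1\lesssim L^c\rho\ell .$$

Now write, for each particle number,

$$\mathfrak a(Yg,Y\chi)-\mathfrak a(g,\chi)=\mathfrak a((Y-1)g,Y\chi)+\mathfrak a(g,(Y-1)\chi).$$

Lemma 3, with $s=1/4$ and $s=0$, bounds this by $L^c(\rho\ell)^{1/4}\|g\|_{1,\nu}$. For $A_-$, exchange the two arguments and use $s=-1/4$. Lemma 4 completes the proof. ∎

Let $F$ have $n\le J+2$ particles, all with momenta at most $\rho$. For a family $\varphi=(\varphi_k)$ of kernels of total momentum $k$, define

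$$X[\varphi]F=n\lambda\,\mathrm{Sym}\big[\,|k|\,\varphi_k(q_{1:m})\,F(k,k_{2:n})\big],\qquad k=q_1+\dots+q_m,$$

summed over the particle number $m$ of $\varphi_k$. This replaces one particle of $F$ by a cloud. In particular $A_+F=X[(\mathfrak n_k)]F$. Put $X_j=X[(\chi_k)]$, and let $A_+^{<\kappa}$ be $A_+$ restricted to $|r|\le\kappa$.

**Lemma 6.** *For $z\in\gamma_0$,*

$$(z-\mathcal L)(F+X_jF)=(z+D_jS)F-(A_+^{<\kappa_j}+A_-)F+e,$$

*where $\|e\|_{-1}/\|F\|_1$ is negligible.*

*Proof.* Let $\Psi$ be the kernel of $X_jF$ before symmetrization. Symmetrization contracts all our norms. The ratios of factorials that occur are at most $L^c$, because $m\le L$ and $n$ is bounded. Hence

$$\|\Psi\|\lesssim L^c\ell\,\|F\|_1.\tag{15}$$

The operators $S$ and $A_+$ act on one particle at a time, and $A_-$ acts on one pair. So $(z+S-A)X_jF$ consists of four contributions.

1. *The operator $S-A$ acts inside the cloud.* By Lemma 5 this gives $(A_+-A_+^{<\kappa})F+(D_j-1)SF$, up to a negligible error. Here we use that the total energy $E$ dominates that of the cloud, so $\|X[(e_k)]F\|_{-1}\lesssim L^c\sup_k\|e_k\|_{-1}\|F\|_1$.

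2. *The operator $S-A$ acts on the other $n-1$ particles.* Their momenta are at most $\rho$. Apply Lemma 1 to them, with the cloud variables fixed. The $\|\cdot\|_{-1}$ norm of this contribution is at most $L^c\rho\|\Psi\|$.

3. *The operator $A_-$ merges a cloud particle with one of the others.* If $p$ is the momentum of the latter and $k'$ is the merged momentum, the kernel is bounded by $L^c|k'|\int_{|p|\le\rho}|\Psi|\,dp$. Since $|k'|^2\le2E$, Cauchy–Schwarz again gives $L^c\rho\|\Psi\|$.

4. *The term $zX_jF$.* Its $\|\cdot\|_{-1}$ norm is at most $L^c\sqrt\mu\,\|\Psi\|$.

The last three are negligible by (15). Adding $(z+S-A)F$ proves the lemma. ∎

***Expansion of the resolvent.*** Starting from $g_0=\mathfrak n^{<\kappa_0}$, define for $0\le j\le J$

$$F_j(z)=(z+D_{j+1}S)^{-1}g_j,\qquad g_{j+1}=(A_+^{<\kappa_{j+1}}+A_-)F_j,\qquad\phi_j(z)=\langle g_0,F_j(z)\rangle .$$

By induction, $F_j$ has at most $j+2$ particles, all with momenta at most $2\kappa_j$. Its particle numbers have the parity of $j$, so $\phi_j=0$ for odd $j$.

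These functions are analytic on

$$\Sigma=\{|\arg z|\le3\pi/4,\ |z|\ge\mu/2\},$$

which contains $\gamma$. Put $\nu=\mu/D_*$. On $\Sigma$ we have $|z+D_jS|\gtrsim D_*(\nu+S)$.

Only relative momenta below $\kappa_{j+1}$ enter the definition of $g_{j+1}$. So Lemma 1 with mass $\nu$ gives $\|g_{j+1}\|_{-1,\nu}\lesssim\sqrt W\|F_j\|_{1,\nu}$. Also $\|g_0\|_{-1,\nu}^2\lesssim W$. Therefore, on $\Sigma$,

$$\|g_j\|_{-1,\nu}+D_*\|F_j\|_{1,\nu}\lesssim\sqrt W\Big(\frac{\sqrt W}{D_*}\Big)^j,\qquad|\phi_j|\lesssim\frac W{D_*}\Big(\frac{\sqrt W}{D_*}\Big)^j.\tag{16}$$

The expansion parameter $\sqrt W/D_*=L^{-1/4+\varepsilon+o(1)}$ is small. This is where (4) and Lemma 2 combine.

Given $m$, choose $J$ so large that $\|g_{J+1}\|_{-1}\le L^{-3m-11}$. Apply Lemma 6 to each component of each $F_j$; the sum over $j$ telescopes. All the kernels have far fewer than $M$ particles, so $\mathcal L_M$ acts on them as $\mathcal L$ does. By (7), for $z\in\gamma_0$,

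$$\Big\|R(z)g_0-\sum_{j\le J}(F_j+X_{j+1}F_j)\Big\|_1\lesssim L^{-3m-11}.\tag{17}$$

Each $X_{j+1}F_j$ has at least three particles, so it is orthogonal to $g_0$. Write $\mathfrak n=g_0+\mathfrak n^{>\kappa_0}$, and use (13) and the symmetry of the resolvent. We obtain

$$\Phi(z)=\langle\mathfrak n+g_0,\chi^0\rangle+\sum_{j\le J}\phi_j(z)+O(L^{-3m-10}),\qquad z\in\gamma_0.\tag{18}$$

The first term does not depend on $z$.

For $j=2$ we need more than (16). Let $\psi(k)=|k|/(|z|+D_*|k|^2)$. For a two-particle kernel $f$, one has $|A_+f|\lesssim\sum_{i\le3}|k_i||f(k_i)|$. Differentiating the three denominators in $\phi_2$ gives

$$|z\phi_2'(z)|\lesssim\sum_{i,i'\le3}\int\frac{\psi(k_i)\psi(k_{i'})}{|z|+D_*S}\cdot\frac{|z|}{|z|+D_*|k_i|^2}.$$

The integral is over triples of zero sum and size at most $2\kappa_1$. If $i=i'$, the free momentum contributes $O(W/D_*)$, and the integral over $k_i$ contributes $O(D_*^{-2})$. If $i\ne i'$, rescaling momenta by $(|z|/D_*)^{1/2}$ bounds the term by a constant times

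$$D_*^{-3}\iint\frac{|x||y|\,d^2x\,d^2y}{(1+|x|^2)^2(1+|y|^2)(1+|x|^2+|y|^2)}.$$

This is finite, because the integral over $y$ is $O((1+|x|^2)^{-1/2})$. Hence

$$|\phi_2(z)-\phi_2(\mu)|\lesssim WD_*^{-3}\big(1+\log(2|z|/\mu)\big),\qquad z\in\Sigma.\tag{19}$$

***Return to real time.*** By (6) and (7), up to an error smaller than any power of $1/T$,

$$C^{(m)}(T)=\frac1{2\pi i}\int_\gamma z^me^{zT}\Phi(z)\,dz .$$

Insert (18). Constants integrate to zero. Since $\int_\gamma|z^me^{zT}||dz|\lesssim(L^3\mu)^{m+1}$, the remainder contributes $O(\mu^{m+1}L^{-7})$. On $\gamma\setminus\gamma_0$, the function $\Phi$ and the explicit terms of (18) are $O(L)$. That part of the contour contributes $\mu^{m+1}$ times a negligible factor, because of the decay of $e^{zT}$.

For each $\phi_j$ we move the contour to $\partial\Sigma$, where $\int|z^me^{zT}||dz|\lesssim\mu^{m+1}$. By (19) and (16), the terms with $j\ge2$ contribute at most

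$$c\,\mu^{m+1}\big(WD_*^{-3}+W^3D_*^{-5}\big)\lesssim\mu^{m+1}L^{-1+6\varepsilon}.$$

Finally, $\phi_0$ is the Laplace transform of

$$2\int_{|r|\le\kappa_0}\cos^22\theta\;e^{-D_1|r|^2t}\,dr=\frac{1-e^{-D_1\kappa_0^2t}}{4\pi D_1t}.$$

Let $\mathfrak D(T)=1+2\lambda^2\int_0^\infty e^{-t/T}C(t)\,dt$. By (6) and (14), $D_1=\mathfrak D(T)+O(WL^{-a})$ and $\mathfrak D(T)\gtrsim L^a$. We have proved

$$T^{m+1}C^{(m)}(T)=\frac{(-1)^mm!}{4\pi\,\mathfrak D(T)}+O(L^{-1+6\varepsilon}).\tag{20}$$

This is a rigorous form of the mode-coupling relation, and it determines $\mathfrak D$. It gives $|C(t)|\lesssim1/(1+t)$. So both $\mathfrak D(T)$ and $D_{bulk}(T)$ differ by $O(1)$ from

$$d(L)=1+2\lambda^2\int_0^{e^L}C(t)\,dt .$$

Taking $m=0$ in (20),

$$d'(L)=\frac{\lambda^2}{2\pi\,d(L)}+O(L^{-1+6\varepsilon}).$$

Since $d\gtrsim L^{1/2-\varepsilon}$, this first yields $d\lesssim L^{1/2+\varepsilon}$. It then yields $(d^2)'=\lambda^2/\pi+O(L^{-1/2+7\varepsilon})$. Thus

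$$d(L)=\lambda\sqrt{L/\pi}+O(L^{7\varepsilon}).$$

Substituting into (20) proves Theorem 1, as $\varepsilon$ is arbitrary. ∎

For Theorem 2 we apply the same contour integral, with $m=0$, to the vector $R(z)\mathfrak n$. We have $\|\cdot\|\le\sqrt T\|\cdot\|_1$ and $\ell_j\le e^{-W}\sqrt T$. So (13), (15) and (17) give

$$\Big\|R(z)\mathfrak n-\chi^0-\sum_{j\le J}F_j(z)\Big\|\lesssim\sqrt T\,L^{-10},\qquad z\in\gamma_0 .$$

On the rest of $\gamma$, each of these vectors has norm $O(\sqrt T\,L)$, so that part again does not contribute.

For $j\ge2$, (16) gives $\|F_j\|^2\le\nu^{-1}\|F_j\|_{1,\nu}^2\lesssim TW^3D_*^{-5}$ on $\Sigma$. For $j=1$, directly,

$$\|F_1\|^2\lesssim\iint\frac{\psi(k)^2\,dk\,dq}{(|z|+D_*(|k|^2+|q|^2))^2}\lesssim\frac1{|z|D_*^3}.$$

The inverse Laplace transform of $F_0$ is $e^{-D_1TS}g_0$. Therefore

$$\|e^{T\mathcal L_M}\mathfrak n-e^{-D_1TS}g_0\|^2\lesssim T^{-1}L^{-1+6\varepsilon}.$$

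Replacing $g_0$ by $\mathfrak n$, and $D_1$ by $D(T)=D_1+O(L^{7\varepsilon})$, changes $e^{-D_1TS}g_0$ by a vector whose squared norm obeys the same bound. The resulting kernel $e^{-D(T)TS}\mathfrak n$ is that of $\tilde{\mathcal J}(T)$. On the torus, $e^{T\mathcal L}\mathfrak n$ is the kernel of $\mathbb E[\mathcal J(T)|H(0)]$. The bound (6) and the convergence of Riemann sums complete the proof. ∎

***Conclusions.*** For the stationary AKPZ equation, at every fixed coupling, the Green–Kubo integrand follows the mode-coupling law $1/(t\sqrt{\log t})$ at each large time, with an explicit amplitude and with all its derivatives. The amplitude is proportional to $1/\lambda$, so a stronger non-linearity produces a weaker tail.

We do not expect the error exponent in (2) to be optimal; it reflects the width $W$ of the range of scales needed to localize the corrector. The proof uses the Gaussian stationary state throughout, and the quarter-turn symmetry in (10). It does not cover the non-linearity $(\partial_1H)^2-b(\partial_2H)^2$ with $b\ne1$, nor discrete growth models.

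**References**

1. B. J. Alder and T. E. Wainwright, Phys. Rev. A **1**, 18 (1970); T. E. Wainwright, B. J. Alder and D. M. Gass, Phys. Rev. A **4**, 233 (1971).
2. D. Forster, D. R. Nelson and M. J. Stephen, Phys. Rev. A **16**, 732 (1977).
3. D. E. Wolf, Phys. Rev. Lett. **67**, 1783 (1991).
4. G. Cannizzaro, D. Erhard and F. Toninelli, *Logarithmic superdiffusivity of the 2-dimensional anisotropic KPZ equation*, arXiv preprint (September 2020).
5. G. Cannizzaro, D. Erhard and F. Toninelli, *The stationary AKPZ equation: logarithmic superdiffusivity*, Comm. Pure Appl. Math. **76** (2023), arXiv:2007.12203.
6. G. Cannizzaro, D. Erhard and P. Schönbauer, *2D anisotropic KPZ at stationarity: scaling, tightness and nontriviality*, Ann. Probab. **49** (2021).
7. G. Cannizzaro, D. Erhard and F. Toninelli, *Weak coupling limit of the anisotropic KPZ equation*, Duke Math. J. **172** (2023), arXiv:2108.09046.
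8. G. Cannizzaro, Q. Moulard and F. Toninelli, *Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension*, arXiv:2501.00344.
9. G. Cannizzaro, T. Klose and Q. Moulard, *Superdiffusive central limit theorem for a class of driven diffusive systems at the critical dimension*, arXiv:2601.05945.
10. Q. Moulard, *Superdiffusive invariance principle for the two-dimensional asymmetric simple exclusion process*, arXiv:2610.18847.
11. S. Armstrong, A. Bou-Rabee and T. Kuusi, *Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift*, arXiv preprint (2024).
12. C. Landim, J. Quastel, M. Salmhofer and H.-T. Yau, Comm. Math. Phys. **244**, 455 (2004); H.-T. Yau, Ann. of Math. **159**, 377 (2004).
13. C. Landim and H.-T. Yau, Probab. Theory Related Fields **108**, 321 (1997).
14. M. Gubinelli and N. Perkowski, *The infinitesimal generator of the stochastic Burgers equation*, Probab. Theory Related Fields **178** (2020).
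15. G. Cannizzaro, M. Gubinelli and F. Toninelli, *Gaussian fluctuations for the stochastic Burgers equation in dimension $d\ge2$*, Comm. Math. Phys. **405** (2024).
16. S. Agmon, *Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations* (Princeton, 1982); J. M. Combes and L. Thomas, Comm. Math. Phys. **34**, 251 (1973); I. Ja. Šneĭberg, Mat. Issled. **9**, 214 (1974).
17. E. M. Stein, *Note on singular integrals*, Proc. Amer. Math. Soc. **8**, 250 (1957); I. I. Hirschman, *Multiplier transformations II*, Duke Math. J. **28**, 45 (1961).
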